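\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Wr}{\mathrm{Wr}}
\newcommand{\mI}{\mathcal{I}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mR}{\mathcal{R}}
\newcommand{\mX}{\mathcal{X}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Optimal Dimension Expanders]{Optimal Dimension Expanders based on Hilbert Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
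A dimension expander is a tuple of linear maps $M_1,\dots,M_d:\F^n\to\F^m$ such that $M_1U+\dots+M_dU$ has much larger dimension than $U$ for every subspace $U$ that is not too large. Such tuples are the linear-algebraic counterpart of expander graphs, and building them has been one of the main uses of subspace designs.

Reineke (2024) determined the best possible expansion over algebraically closed fields, and Jezernik and Reineke (2026) showed that random tuples over finite fields approach it. Explicit constructions have fallen short of this bound. The strongest, due to Guruswami, Resch and Xing, expands by a factor $(1-\eps)d$ when $d$ is large in terms of $\eps$ and the field has linear size.

We give explicit tuples that attain the optimum exactly, for all $d,n,m$ and at every subspace dimension, over every field with more than $n+m$ elements. They are thus an analog of explicit Ramanujan graphs. The maps are rescaled Hilbert matrices and their $q$-analogs. The same method yields subspace designs with optimal intersection patterns, explicit representations of every quiver over $\QQ$ that have only the unavoidable subrepresentations, and, for large $p$, explicit $p$-groups matching Ol'shanskii's bound on abelian subgroups.
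\end{abstract}

\maketitle

\section{Introduction}

Many objects of Boolean pseudorandomness have linear-algebraic versions, in which sets become subspaces and cardinality becomes dimension. Forbes and Guruswami~\cite{FG15} showed that these objects are tied together by reductions, with subspace designs at the center. A principal goal of this theory is to construct the following version of an expander graph.

\begin{defn}
Linear maps $M_1,\dots,M_d:\F^n\to\F^m$ \emph{expand} a subspace $U\subseteq\F^n$ by a factor $\beta$ if $\dim(M_1U+\dots+M_dU)\ge\beta\dim U$. A tuple that expands all subspaces up to a given dimension by a factor $\beta>1$ is a \emph{dimension expander} of \emph{degree} $d$.
\end{defn}

Explicit dimension expanders of constant degree, with $m=n$, were found by Lubotzky and Zelmanov~\cite{LZ08} in characteristic zero. Bourgain and Yehudayoff~\cite{BY13} obtained them over all fields through monotone expanders, following Dvir and Shpilka~\cite{DS11}. In these works the expansion factor is an unspecified constant larger than one.

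Subspace designs gave quantitatively better results. Starting from the designs of Guruswami and Kopparty~\cite{GK16}, Forbes and Guruswami reached the factor $\Omega(\sqrt d)$ over large fields. Guruswami, Xing and Yuan~\cite{GXY18} carried this approach to small fields by means of cyclotomic function fields, with logarithmic degree. Guruswami, Resch and Xing~\cite{GRX21} then obtained the factor $(1-\eps)d$ for subspaces of dimension at most $(1-\eps)n/d$, provided that $d$ is large in terms of $\eps$ and $|\F|\ge\Omega(n)$.

The best possible expansion is known, but only through non-constructive arguments. For $k\ge2$ put
\[
\eps_k=\tfrac12\Bigl(k+1-\sqrt{k^2-2k+5}\Bigr).
\]
Following~\cite{LZ08}, call $T_1,\dots,T_k:\F^n\to\F^n$ an \emph{$\eps$-expander} if these maps, together with the identity, expand all subspaces of dimension at most $n/2$ by a factor $1+\eps$.

\begin{theorem}[Generic and random tuples~\cite{Rei24,JR26}]\label{thm:generic}
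Over an algebraically closed field, $\eps$-expanders with $k$ maps exist in every dimension $n$ if and only if $\eps\le\eps_k$. Over a finite field, for every fixed $\eps<\eps_k$, a random $k$-tuple is an $\eps$-expander with probability tending to one as $n\to\infty$.
\end{theorem}

Jezernik and Reineke compare the second statement to Friedman's theorem that random regular graphs are almost Ramanujan. What has been missing is the analog of the Ramanujan graphs themselves, namely explicit maps that meet the bound.

\medskip\noindent{\bf Our construction.}
We construct such maps. They are optimal at every subspace dimension simultaneously, and in the unbalanced case $m\ne n$ as well. Throughout, $\Fb$ is an algebraic closure of $\F$.

\begin{theorem}[Main Theorem]\label{thm:main}
Let $d,n,m$ be positive integers and let $\F$ be a field with more than $n+m$ elements. There are explicit\footnote{That is, computed by a deterministic algorithm with polynomially many field operations, given sufficiently many distinct elements of $\F$. Over finite fields and over $\QQ$ the bit complexity is polynomial too.} Hankel matrices $M_1,\dots,M_d\in\F^{m\times n}$ such that the following hold for every subspace $U\subseteq\Fb^n$, where $u=\dim U$ and $v=\dim(M_1U+\dots+M_dU)$.
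\begin{itemize}
\item[(i)] $(du-v)(m-v)\le u(n-u)$.
\item[(ii)] For \emph{every} tuple $M_1',\dots,M_d'\in\Fb^{m\times n}$ there is a $u$-dimensional subspace $U'\subseteq\Fb^n$ with $\dim(M_1'U'+\dots+M_d'U')\le v$.
\end{itemize}
\end{theorem}

Part (i) bounds the loss $du-v$. Part (ii) says that no tuple does better over $\Fb$, even by a single dimension and even for a single value of $u$. The matrices are easy to write down. In characteristic zero one may take the rescaled Hilbert matrices
\begin{equation}\label{eq:hilbert}
M_k=\left(\frac{k^{\,i+j+1}}{i+j+1}\right)_{0\le j<m,\ 0\le i<n},\qquad k=1,\dots,d.
\end{equation}
For $m=n$ the theorem specializes as follows.

\begin{cor}\label{cor:balanced}
Let $|\F|>2n$.
\begin{itemize}
\item[(a)] For every $k\ge2$ there is an explicit $\eps_k$-expander $T_1,\dots,T_k$ on $\F^n$.
\item[(b)] For every $d$ there are $d$ explicit maps on $\F^n$ which, for every $\eta\in(0,1)$, expand all subspaces of dimension at most $(1-\eta)n/d$ by a factor $d-1/\eta$.
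\end{itemize}
\end{cor}

Thus the additive loss $\eps d$ of \cite{GRX21} becomes a constant independent of $d$, and no lower bound on the degree is needed. For example, two maps suffice for the optimal $\eps_2=(3-\sqrt5)/2$.

The result has two limitations. First, the field has linear size, as in \cite{GK16,GRX21}. Over a fixed field such as $\F_2$ we obtain the optimal factor $d-1-\eps$ only for subspaces up to dimension $\Omega_{d,\eps}(n/\log n)$ (Theorem~\ref{thm:small}). Second, part (ii) compares tuples over $\Fb$. Over a finite field our maps match the random ones of Theorem~\ref{thm:generic}. We do not know whether some tuple can do substantially better on large subspaces defined over that field.

\medskip\noindent{\bf Subspace designs and arbitrary quivers.}
Subspace designs were introduced by Guruswami and Xing~\cite{GX13}. Subspaces $H_1,\dots,H_M$ of $\F^m$ form an $(s,L)$-subspace design if $\sum_j\dim(W\cap H_j)\le L$ for all $W$ of dimension $s$. For subspaces of codimension $t\ge s$, the folded Reed--Solomon designs of \cite{GK16} achieve $L\le sm/(t-s+1)$. Brakensiek, Chen, Dhar and Zhang~\cite{BCDZ25} sharpened the analysis and proved a matching impossibility result over algebraically closed fields. Recent work on small fields includes \cite{GRSZ26,CDG26}. We show that the designs of \cite{GK16}, with suitably spaced evaluation points, are optimal for the whole intersection pattern and for all $s$, including $s>t$.

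\begin{theorem}\label{thm:design}
Let $0\le t\le m$ and $|\F|>Mm$. There are explicit subspaces $H_1,\dots,H_M\subseteq\F^m$ of codimension $t$ such that for every $W\subseteq\Fb^m$, with $s=\dim W$ and $k_j=\dim(W\cap H_j)$,
\[
\sum_{j=1}^M k_j(t-s+k_j)\le s(m-s).
\]
Moreover, for all subspaces $H_1',\dots,H_M'\subseteq\Fb^m$ of codimension $t$ there is an $s$-dimensional $W'$ with $\dim(W'\cap H_j')\ge k_j$ for every $j$.
\end{theorem}

Expanders and designs are both special cases of one notion. A \emph{quiver} is a finite directed graph, with loops and multiple arrows allowed. A \emph{representation} with dimension vector $(n_i)$ has a space $V_i$ of dimension $n_i$ at each vertex $i$ and a linear map $V_a:V_i\to V_j$ on each arrow $a:i\to j$. A \emph{subrepresentation} is a family of subspaces $W_i\subseteq V_i$ with $V_aW_i\subseteq W_j$ for all arrows. Schofield~\cite{Sch92} described the dimension vectors of subrepresentations that occur in every representation. A generic representation has no others. We make this explicit.

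\begin{theorem}\label{thm:quiver}
Let $K$ be $\QQ$, or $\F_p(T)$ for a fixed prime $p$. Given a quiver and a dimension vector $(n_i)$, one can construct a representation $V$ over $K$, in time polynomial in the size of the quiver and $\sum_i n_i$, with the following property. If $V$ has a subrepresentation of dimension vector $(e_i)$ over $\overline K$, then so does every representation of dimension vector $(n_i)$ over $\overline K$.
\end{theorem}

In particular, the single representation $V$ is stable for every slope function for which a stable representation exists. It also realizes explicitly, over $\overline K$, the expander representations of wild quivers whose existence was proved in \cite{Rei24b}.

\medskip\noindent{\bf Application to abelian subgroups of $p$-groups.}
Ol'shanskii~\cite{Ols78} showed by counting that there are groups of order $p^N$ whose abelian subgroups all have order at most $p^{\sqrt{8N}}$. The underlying problem asks for $k$ alternating forms with no large subspace on which they all vanish. Buhler, Gupta and Harris~\cite{BGH87} showed that over an algebraically closed field of characteristic other than two, and for $k\ge2$, the optimum is $\lfloor(2n+k)/(k+2)\rfloor$. Their forms are generic. A variant of our matrices attains the same value.

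\begin{theorem}\label{thm:groups}
If $|\F|>2n$, there are $k$ explicit alternating forms on $\F^n$ such that every subspace of $\Fb^n$ on which they all vanish has dimension at most $(2n+k)/(k+2)$. Consequently, for $N\ge2$ and every prime $p>2N$, there is an explicit group of order $p^N$ whose abelian subgroups have order at most $p^{\sqrt{8N}}$.
\end{theorem}

\medskip\noindent{\bf Construction approach.}
View the $M_k$ as bilinear forms. A subspace that expands poorly gives subspaces $A\subseteq\F^n$ and $B\subseteq\F^m$, of dimensions $a$ and $b$, such that all $d$ forms vanish on $A\times B$. These are $dab$ equations in $a(n-a)+b(m-b)$ unknowns. The content of part (i) of Theorem~\ref{thm:main} is that, for our matrices, there is no solution when the equations outnumber the unknowns.

The argument of Guruswami and Kopparty attaches a nonzero polynomial, the folded Wronskian, to a subspace and compares its roots with its degree. The expanders of \cite{FG15,GXY18,GRX21} use the resulting designs inside a further construction, which loses in the parameters. We instead apply root counting to the expander itself. This calls for a polynomial $\Delta_{A,B}(x)$ that has at most one nonzero root per unknown and at least one per equation.

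Suppose that $a=b$. Take $M_k=H(\alpha_k)$, where $H(x)$ has entries $x^{i+j+1}/(1-\gamma^{i+j+1})$, and let $\Delta_{A,B}(x)$ be the determinant of $H(x)$ restricted to $A\times B$. All minors of $H(1)$ are nonzero, and this gives $\Delta_{A,B}\ne0$ with the desired bound on its roots. If $H(\alpha)$ vanishes on $A\times B$, then $\alpha$ is a root of multiplicity $a$, but we need $a^2$ roots. The remaining ones come from the fact that $H(x)-H(\gamma x)$ has rank one. The corank at $\gamma^h\alpha$ is therefore at least $a-|h|$, and these numbers add up to exactly $a^2$.

The closest antecedent is the theorem of Eisenbud and Harris~\cite{EH83} that, in characteristic zero, Schubert varieties defined by osculating flags of the rational normal curve intersect properly. Their proof also counts the roots of a Wronskian. Theorem~\ref{thm:design} is a folded form of their theorem, and a version for additive shifts appears in \cite{MV03}. The links between subrepresentations, dimension counts and Schubert calculus come from \cite{Sch92,CB96,DSW07}, and their relevance to dimension expanders from \cite{Rei24}. The rank-one identity is an instance of displacement rank~\cite{KKM79}.

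\medskip\noindent{\bf Organization.}
Section~\ref{sec:2} collects facts on Pl\"ucker coordinates and incidence varieties. In Section~\ref{sec:3} we construct the expanders and prove Theorem~\ref{thm:main}. Section~\ref{sec:4} derives Corollary~\ref{cor:balanced}, treats the matrices \eqref{eq:hilbert} and small fields, and proves Theorem~\ref{thm:groups}. Section~\ref{sec:5} proves Theorems~\ref{thm:design} and~\ref{thm:quiver}.

\section{Preliminaries}\label{sec:2}

\noindent{\bf Background on Pl\"ucker coordinates.}
Coordinates of $\F^n$ are indexed by $0,\dots,n-1$, and we identify $\F^n$ with the space $\F[X]_{<n}$ of polynomials of degree less than $n$. For a set $S$ of $s$ indices, write $\Sigma S$ for the sum of its elements. Then
\begin{equation}\label{eq:range}
\binom s2\le\Sigma S\le\binom s2+s(n-s).
\end{equation}
Let $W\subseteq\F^n$ have dimension $s$, and write a basis as the columns of an $n\times s$ matrix. The minor on the rows $S$ is the Pl\"ucker coordinate $p_S(W)$. A change of basis multiplies all these coordinates by one nonzero scalar. Let $S^-(W)$ be the set of positions at which some nonzero vector of $W$ has its first nonzero entry. Define $S^+(W)$ in the same way using last nonzero entries. By Gaussian elimination both sets have $s$ elements.

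\begin{lemma}\label{lem:pivot}
\begin{itemize}
\item[(a)] The coordinates of $W$ indexed by $S^-(W)$ and by $S^+(W)$ are nonzero. If $p_S(W)\ne0$ and $S\ne S^+(W)$, then $\Sigma S<\Sigma S^+(W)$.
\item[(b)] If $W$ and $W'$ are orthogonal under the standard bilinear form, then $S^+(W)$ and $S^-(W')$ are disjoint. In particular, $S^-(W^\perp)$ is the complement of $S^+(W)$.
\end{itemize}
\end{lemma}
\begin{proof}
In a suitable echelon basis, each of the two minors in (a) is triangular with nonzero diagonal. Take a basis whose vectors have distinct last positions. A nonzero term of a minor on the rows $S$ assigns to each basis vector a row no later than its last position. This gives the second claim in (a). For (b), a vector that ends at position $i$ and a vector that begins at position $i$ have nonzero inner product.
\end{proof}

Roots of polynomials are always counted with multiplicity. We produce them as in \cite{GK16}.

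\begin{lemma}\label{lem:corank}
Let $N(x)$ be a square matrix of polynomials. If $N(\xi)$ has corank $c$, then $(x-\xi)^c$ divides $\det N(x)$.
\end{lemma}
\begin{proof}
After a constant invertible change of columns, $c$ columns vanish at $\xi$.
\end{proof}

\noindent{\bf Background on incidence varieties.}
Here the field is algebraically closed. The Grassmannian $\Gr(s,n)$ is an irreducible projective variety of dimension $s(n-s)$. A product of Grassmannians embeds in projective space by the products of Pl\"ucker coordinates, one from each factor. We use three standard facts~\cite{Har77}:
\begin{itemize}
\item a nonempty closed subset of projective space of dimension $D$ meets the common zero set of any $D$ linear forms;
\item projection along a projective variety is a closed map;
\item a nonempty fiber of a dominant morphism $\mI\to Y$ of irreducible varieties has dimension at least $\dim\mI-\dim Y$.
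\end{itemize}

\begin{lemma}\label{lem:incidence}
Let $\mR$ and $\mX$ be irreducible varieties, with $\mX$ projective, and let $\mI\subseteq\mR\times\mX$ be closed and irreducible of codimension $c$. If some fiber of $\mI\to\mR$ is nonempty and has dimension at most $\dim\mX-c$, then all fibers are nonempty.
\end{lemma}
\begin{proof}
The image $Y$ of $\mI$ is closed and irreducible. The given fiber shows that
\[
\dim\mX-c\ge\dim\mI-\dim Y=\dim\mR+\dim\mX-c-\dim Y.
\]
Hence $\dim Y\ge\dim\mR$, and so $Y=\mR$.
\end{proof}

\section{Construction of dimension expanders}\label{sec:3}

\subsection{Hilbert determinant}
Fix $\gamma\in\F^*$ of multiplicative order at least $n+m$, possibly infinite. For $f=\sum_{i<n}f_iX^i$ and $g=\sum_{j<m}g_jX^j$ define
\[
\langle f,g\rangle_x=\sum_{i,j}f_ig_j\,\frac{x^{i+j+1}}{1-\gamma^{i+j+1}}.
\]
The denominators are nonzero since $1\le i+j+1<n+m$. Let $H(x)$ be the $m\times n$ Hankel matrix of this form, so that $\langle f,g\rangle_x=g^{\mathsf T}H(x)f$. Directly from the definition,
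\begin{equation}\label{eq:step}
\langle f,g\rangle_x-\langle f,g\rangle_{\gamma x}=x\,f(x)\,g(x).
\end{equation}

Let $A\subseteq\Fb^n$ and $B\subseteq\Fb^m$ have dimensions $a\ge b\ge1$, and put $e=a-b$. To obtain a square matrix we add $e$ rows of evaluations.

\begin{defn}[Hilbert determinant]\label{def:delta}
Fix bases $f^1,\dots,f^a$ of $A$ and $g^1,\dots,g^b$ of $B$. Let $N(x)$ be the $a\times a$ matrix whose $l$-th column is
\[
\bigl(\langle f^l,g^1\rangle_x,\ \dots,\ \langle f^l,g^b\rangle_x,\ f^l(x),\ f^l(\gamma x),\ \dots,\ f^l(\gamma^{e-1}x)\bigr).
\]
We put $\Delta_{A,B}(x)=\det N(x)$.
\end{defn}

Let $C$ be the matrix with columns indexed by $0\le i<n$ that has the $m$ rows $\bigl(1/(1-\gamma^{i+j+1})\bigr)_i$ for $0\le j<m$, followed by the $e$ rows $(\gamma^{hi})_i$ for $0\le h<e$. For a set $S$ of $a$ columns and a set $T$ of $b$ indices $j$, let $c_{S,T}$ be the minor of $C$ on the columns $S$, the rows $T$ and the last $e$ rows. This is a Cauchy--Vandermonde determinant.

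\begin{lemma}\label{lem:cauchy}
Every $c_{S,T}$ is nonzero.
\end{lemma}
\begin{proof}
A linear relation among the rows gives a rational function
\[
\phi(y)=\sum_{j\in T}\frac{\lambda_j}{1-\gamma^{j+1}y}+\sum_{h<e}\mu_hy^h
\]
that vanishes at the $a$ distinct points $\gamma^i$, $i\in S$. Multiplying by $\prod_{j\in T}(1-\gamma^{j+1}y)$ gives a polynomial of degree at most $b+e-1=a-1$, so $\phi=0$. The points $\gamma^{-j-1}$ are distinct. Hence all $\lambda_j$ vanish, and then so do all $\mu_h$.
\end{proof}

\begin{lemma}\label{lem:few}
The polynomial $\Delta_{A,B}$ is nonzero and has at most $a(n-a)+b(m-b)$ nonzero roots. Its value at any fixed point is a linear form in the products $p_S(A)p_T(B)$.
\end{lemma}
\begin{proof}
Let $F$ and $G$ be the $n\times a$ and $m\times b$ matrices of the two bases. Then
\[
N(x)=\begin{pmatrix}G^{\mathsf T}\,\mathrm{diag}(x^{j+1})&0\\0&I_e\end{pmatrix}\,C\;\mathrm{diag}(x^i)\,F.
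\]
Two applications of the Cauchy--Binet formula give
\begin{equation}\label{eq:binet}
\Delta_{A,B}(x)=\sum_{|S|=a,\ |T|=b}c_{S,T}\,p_S(A)\,p_T(B)\,x^{\Sigma S+\Sigma T+b}.
\end{equation}
This proves the last claim. By Lemmas~\ref{lem:pivot}(a) and~\ref{lem:cauchy}, the term with $S=S^+(A)$ and $T=S^+(B)$ is nonzero, and all other nonzero terms have smaller degree. So $\Delta_{A,B}\ne0$. By \eqref{eq:range}, any two exponents in \eqref{eq:binet} differ by at most $a(n-a)+b(m-b)$, which bounds the number of nonzero roots.
\end{proof}

The next lemma turns a drop in rank at one point into quadratically many roots.

\begin{lemma}\label{lem:many}
Let $\alpha\in\Fb^*$, and suppose that $\langle\cdot,\cdot\rangle_\alpha$ has rank $r$ on $A\times B$. Then $\Delta_{A,B}$ has at least $(a-r)(b-r)$ roots among the points $\gamma^h\alpha$ with $-a<h<b$.
\end{lemma}
\begin{proof}
Regard the rows of $N(\gamma^h\alpha)$ as linear functionals on $A$. The functionals $\langle\cdot,g\rangle_\alpha$ with $g\in B$ form a space $R$ of dimension $r$. For $u\in\ZZ$ let $\mathrm{ev}_u$ be evaluation at $\gamma^u\alpha$.

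By \eqref{eq:step}, the difference $\langle\cdot,g\rangle_{\gamma^h\alpha}-\langle\cdot,g\rangle_\alpha$ is a combination of the $\mathrm{ev}_u$ with $0\le u<h$ when $h\ge0$, and with $h\le u<0$ when $h<0$. The last $e$ rows are the $\mathrm{ev}_u$ with $h\le u<h+e$. So every row lies in
\[
R+\mathrm{span}\{\mathrm{ev}_u:\ \min(h,0)\le u<\max(h+e,0)\}.
\]
The number of indices $u$ here is $e+\delta(h)$, where $\delta(h)$ is the distance from $h$ to the interval $[-e,0]$. With $c=b-r$, the corank of $N(\gamma^h\alpha)$ is therefore at least
\[
a-r-e-\delta(h)=c-\delta(h).
\]
This bound is positive only for $h$ in the range $-a<h<b$, and the points $\gamma^h\alpha$ in that range are distinct. By Lemma~\ref{lem:corank}, the number of roots among them is at least
\[
\sum_{h\in\ZZ}\max\bigl(c-\delta(h),0\bigr)=c(e+1)+2\binom c2=c(c+e)=(b-r)(a-r).\qedhere
\]
\end{proof}

\subsection{Construction}
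We choose the points so that the roots they produce do not overlap.

\begin{defn}
Elements $\alpha_1,\dots,\alpha_d\in\Fb^*$ are \emph{$N$-separated} if the $dN$ elements $\gamma^h\alpha_k$, for $0\le h<N$ and $1\le k\le d$, are distinct.
\end{defn}

The same then holds when $h$ runs over any $N$ consecutive integers.

\begin{theorem}\label{thm:rank}
Let $\alpha_1,\dots,\alpha_d$ be $(n+m)$-separated. Let $A\subseteq\Fb^n$ and $B\subseteq\Fb^m$ be subspaces of any dimensions $a$ and $b$, and let $r_k$ be the rank of $H(\alpha_k)$ on $A\times B$. Then
\begin{equation}\label{eq:rank}
\sum_{k=1}^d(a-r_k)(b-r_k)\le a(n-a)+b(m-b).
\end{equation}
If all $r_k$ are zero, then any $d$ bilinear forms on $\Fb^n\times\Fb^m$ vanish together on some $A'\times B'$ with $\dim A'=a$ and $\dim B'=b$.
\end{theorem}
\begin{proof}
Both claims are trivial if $ab=0$. The definition of $\langle f,g\rangle_x$ is symmetric in its two arguments, so we may assume $a\ge b\ge1$. The points $\gamma^h\alpha_k$ with $-a<h<b$ and $1\le k\le d$ are distinct and nonzero. Call their set $\Omega$. By Lemma~\ref{lem:many}, the left side of \eqref{eq:rank} is at most the number of roots of $\Delta_{A,B}$ in $\Omega$. Lemma~\ref{lem:few} now gives \eqref{eq:rank}.

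For the second claim put $\mX=\Gr(a,n)\times\Gr(b,m)$. Let $Z\subseteq\mX$ be the closed set of pairs on which all $H(\alpha_k)$ vanish. It is nonempty, say of dimension $D$. Choose distinct $\xi_1,\dots,\xi_D\in\Fb^*\setminus\Omega$. The conditions $\Delta_{A',B'}(\xi_l)=0$ are linear in the projective coordinates of $\mX$, so some $(A',B')\in Z$ satisfies all of them. The polynomial $\Delta_{A',B'}$ then has at least $dab+D$ nonzero roots. Hence $D\le\dim\mX-dab$.

Let $\mR$ be the space of all $d$-tuples of forms. Let $\mI\subseteq\mR\times\mX$ consist of the tuples and pairs such that the tuple vanishes on the pair. It is a vector bundle over $\mX$, so it is irreducible, and it has codimension $dab$. One of its fibers over $\mR$ is $Z$. Lemma~\ref{lem:incidence} completes the proof.
\end{proof}

\subsection{Picking the points}
Separated points inside $\F$ require $|\F|>d(n+m)$. To remove the factor $d$ we take conjugate points in an extension field, an idea used for subspace designs in \cite{GK16}.

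\begin{lemma}\label{lem:points}
Let $1\le d<N<|\F|$. One can find explicitly an element $\gamma\in\F^*$, points $\alpha_1,\dots,\alpha_d\in\Fb^*$ that are $N$-separated, and an invertible matrix $(\lambda_{kl})$ over $\Fb$ such that $\sum_l\lambda_{kl}\alpha_l^{\,j}\in\F$ for all $k$ and all $j\ge0$.
\end{lemma}
\begin{proof}
Suppose first that $|\F|>dN$. Then $\F$ has an element $\gamma$ of order at least $dN$. Fewer than $(dN)^2$ elements have smaller order, so $\gamma$ can be found by search. Take $\alpha_k=\gamma^{(k-1)N}$ and the identity matrix.

Otherwise $\F=\F_q$ with $N<q\le dN$. Find a generator $\theta$ of $\F_{q^2}^*$ by search, and put $\gamma=\theta^{q+1}$. This element generates $\F_q^*$ and has order at least $N$. Take the points $\theta^l,\theta^{lq}$ for $1\le l\le d/2$, followed by $1$ if $d$ is odd. Their classes in $\F_{q^2}^*/\F_q^*\cong\ZZ/(q+1)$ are $l$, $-l$ and $0$. These are distinct because $d<q$, so the points are $N$-separated. Let $(\lambda_{kl})$ be block diagonal, with the block $\left(\begin{smallmatrix}1&1\\ \theta&\theta^q\end{smallmatrix}\right)$ for each conjugate pair and the block $(1)$ for the point $1$. The blocks are invertible, and the sums belonging to a conjugate pair are traces from $\F_{q^2}$ to $\F_q$.
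\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $d<n+m$. Apply Lemma~\ref{lem:points} with $N=n+m$, and put $M_k=\sum_l\lambda_{kl}H(\alpha_l)$. These are Hankel matrices over $\F$, and over $\Fb$ they span the same space as the $H(\alpha_l)$. Given $U$, take $A=U$ and $B=(\sum_kM_kU)^\perp$. Then $a=u$, $b=m-v$, and every $r_k$ is zero. Inequality \eqref{eq:rank} reads
\[
du(m-v)\le u(n-u)+v(m-v),
\]
which is (i). If the forms of $M_1',\dots,M_d'$ vanish on $A'\times B'$, then these matrices map $A'$ into $B'^\perp$, a space of dimension $v$. So (ii) follows from the second claim of Theorem~\ref{thm:rank}.

If $d\ge n+m$, take the tuple for $n+m-1$ and append zero matrices. For $a,b\ge1$ we have $a(n-a)+b(m-b)\le(n+m-2)ab$. Hence \eqref{eq:rank} forces $u=0$ or $v=m$, and then (i) and (ii) are trivial.
\end{proof}

\section{Expanders and alternating forms from Hilbert matrices}\label{sec:4}

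\noindent{\bf The balanced case.}
We first specialize the Main Theorem to $m=n$.

\begin{proof}[Proof of Corollary~\ref{cor:balanced}]
For (b), we have $v\le du\le(1-\eta)n$. So $n-v\ge\eta n$, and Theorem~\ref{thm:main}(i) gives $du-v\le u/\eta$.

For (a), take $d=k+1$. The $\Fb$-span of $M_1,M_2$ contains $H(\alpha_1)$, which is invertible by Lemma~\ref{lem:cauchy}. So $\det(M_1+tM_2)$ is a nonzero polynomial in $t$ of degree at most $n$. Choose $t\in\F$ that is not a root and replace $M_1$ by $M_1+tM_2$. Put $T_i=M_1^{-1}M_{i+1}$. Then $U+\sum_iT_iU$ has dimension $v$. Let $1\le u\le n/2$ and write $v=u+r$. As in \cite{JR26}, inequality (i) rearranges to
\[
\bigl(r^2-(k+1)ru+(k-1)u^2\bigr)+(n-2u)\bigl((k-1)u-r\bigr)\le0.
\]
The number $\eps_k$ is the smaller root of $y^2-(k+1)y+(k-1)$, and $\eps_k<1$. If $r<\eps_ku$, the first summand above is positive and the second is nonnegative. Hence $r\ge\eps_ku$.
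\end{proof}

\begin{rmk}\label{rmk:lower}
The limit $d-1$ of the factor in (b) cannot be improved over any field. Let $M_1,\dots,M_d$ be any maps on $\F^n$, with $d\ge2$. Start with $U=0$ and a line $V$. As long as $\dim V=\dim U+1<n$, pick $w\in M_1^{-1}(V)\setminus U$, add $w$ to $U$, and enlarge $V$ by one dimension so that it contains $M_2w$. Throughout, $M_1U+M_2U\subseteq V$. So for every $u<n$ some $u$-dimensional subspace has $v\le(d-1)u+1$.
\end{rmk}

\noindent{\bf The large characteristic case.}
When the characteristic is large, derivatives can replace the shift by $\gamma$. This gives the matrices \eqref{eq:hilbert}.

\begin{theorem}\label{thm:char0}
Let $\F$ have characteristic zero or at least $n+m$, and let $\alpha_1,\dots,\alpha_d\in\F^*$ be distinct. Then the matrices $M_k=\bigl(\alpha_k^{i+j+1}/(i+j+1)\bigr)_{j,i}$ satisfy {\rm(i)} and {\rm(ii)} of Theorem~\ref{thm:main}.
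\end{theorem}
\begin{proof}
In Definition~\ref{def:delta}, use the formal integral $\langle f,g\rangle_x=\int_0^xfg$, and use the derivatives of $f^l$ of orders $0,\dots,e-1$ at $x$ as the last $e$ entries. The rows of $C$ become $1/(i+j+1)$ and $i(i-1)\cdots(i-h+1)$. Lemma~\ref{lem:cauchy} holds with the same proof, now for the function $\sum_j\lambda_j/(y+j+1)+\sum_h\mu_h\,y(y-1)\cdots(y-h+1)$ and the points $y=i$. Formula \eqref{eq:binet} holds with the exponent $\Sigma S+\Sigma T+b-\binom e2$, so Lemma~\ref{lem:few} remains true. This exponent is at least
\[
\binom a2+\binom b2+b-\binom{a-b}2=ab.
\]
Thus $x^{ab}$ divides $\Delta_{A,B}(x)$ for all $A$ and $B$.

Suppose that $\langle\cdot,\cdot\rangle_\alpha$ vanishes on $A\times B$. Then $\int_0^xfg=\int_\alpha^xfg$ for $f\in A$ and $g\in B$. So $\Delta_{A,B}(\alpha+y)=\Delta_{A',B'}(y)$, where $A'$ and $B'$ arise by substituting $X+\alpha$ for $X$. Hence $\alpha$ is a root of multiplicity at least $ab$. This replaces Lemma~\ref{lem:many} for $r=0$. The proof of Theorem~\ref{thm:rank} for $r_1=\dots=r_d=0$ now applies with $\Omega=\{\alpha_1,\dots,\alpha_d\}$, and (i) and (ii) follow as before.
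\end{proof}

\noindent{\bf The small field case.}
Restriction of scalars preserves the expansion factor, at the price of a logarithmic factor in the range of dimensions.

\begin{theorem}\label{thm:small}
Let $q$ be any prime power and let $q^r>2n$. There are $d$ explicit maps on $\F_q^{rn}$ which, for every $\eta\in(0,1)$, expand all subspaces of dimension at most $(1-\eta)n/d$ by a factor $d-1/\eta$.
\end{theorem}
\begin{proof}
Let $L=\F_{q^r}$, and view the maps $M_k$ of Corollary~\ref{cor:balanced}(b) on $L^n$ as $\F_q$-linear. Let $\sigma_1,\dots,\sigma_r$ be the automorphisms of $L$ over $\F_q$. The map $x\otimes c\mapsto(c\,\sigma_l(x))_l$ identifies $L^n\otimes_{\F_q}L$ with $(L^n)^r$, and $M_k$ acts on the $l$-th summand as $\sigma_l(M_k)$. Each conjugate tuple has the same expansion as the original one.

For an $L$-subspace $W\subseteq(L^n)^r$, let $W_l$ be the set of $l$-th components of those vectors of $W$ whose earlier components vanish. Then $\dim W=\sum_l\dim W_l$. Given an $\F_q$-subspace $U$ in the stated range, put $W=U\otimes L$ and $W'=\sum_kM_kW$. We have $\dim W_l\le\dim U$ and $W_l'\supseteq\sum_k\sigma_l(M_k)W_l$. Hence $\dim W'_l\ge(d-1/\eta)\dim W_l$. Summing over $l$ proves the claim.
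\end{proof}

\noindent{\bf The alternating case.}
The alternating forms are a rank-one perturbation of the forms of Section~\ref{sec:3}, after a diagonal change of basis in one argument.

\begin{proof}[Proof of Theorem~\ref{thm:groups}]
We may assume $k<2n$. Indeed, for $k=2n-1$ the bound is already less than $2$, and zero forms can be appended. Take $m=n$ and apply Lemma~\ref{lem:points} with $d=k$ and $N=2n$. Define the alternating form
\[
\omega_x(f,g)=\sum_{i,j<n}f_ig_j\,\frac{\gamma^i-\gamma^j}{1-\gamma^{i+j+1}}\,x^{i+j+1}.
\]
Our forms are the $k$ combinations of $\omega_{\alpha_1},\dots,\omega_{\alpha_k}$ given by the matrix of that lemma. They are defined over $\F$ and have the same span over $\Fb$ as the $\omega_{\alpha_l}$.

Let $D$ be the linear map $X^i\mapsto(\gamma^i-\gamma^{-i-1})X^i$ on $\Fb[X]_{<n}$. It is invertible because $\gamma^{2i+1}\ne1$ for $i<n$. The identity $\gamma^i-\gamma^j=(\gamma^i-\gamma^{-i-1})+\gamma^{-i-1}(1-\gamma^{i+j+1})$ gives
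\[
\omega_x(f,g)=\langle Df,g\rangle_x+(x/\gamma)\,f(x/\gamma)\,g(x).
\]
Suppose that $\omega_\alpha$ vanishes on $A\times A$, where $\dim A=a\ge1$. For each $f\in A$, the functional $g\mapsto\langle Df,g\rangle_\alpha$ on $A$ is then a multiple of evaluation at $\alpha$. By \eqref{eq:step}, the functional $g\mapsto\langle Df,g\rangle_{\gamma^h\alpha}$ is a combination of evaluations at the points $\gamma^u\alpha$, with $0\le u<h$ if $h\ge1$, and with $h\le u\le0$ if $h\le0$. So the rank of $H(\gamma^h\alpha)$ on $DA\times A$ is at most $h$ in the first case and at most $1-h$ in the second. By Lemma~\ref{lem:corank}, the polynomial $\Delta_{DA,A}$ has at least $2\binom a2$ roots among the points $\gamma^h\alpha$ with $|h|<a$.

If all our forms vanish on $A\times A$, this applies to each $\alpha_l$, with disjoint sets of points. Lemma~\ref{lem:few} gives $ka(a-1)\le2a(n-a)$, that is, $a\le(2n+k)/(k+2)$.

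For the groups, put $k=\lceil\sqrt{2N+2}\,\rceil-2$ and $n=N-k$, and work over $\F_p$. Let $\beta:\F_p^n\times\F_p^n\to\F_p^k$ be given by the upper triangular parts of the $k$ matrices of our forms. Give $\F_p^n\times\F_p^k$ the product $(x,z)(x',z')=(x+x',\,z+z'+\beta(x,x'))$. Two elements commute exactly when all $k$ forms vanish at $(x,x')$. An abelian subgroup therefore projects to a subspace of $\F_p^n$ on which the forms vanish. The base-$p$ logarithm of its order is at most
\[
k+\frac{2n+k}{k+2}=(k+2)+\frac{2N+2}{k+2}-3\le2\sqrt{2N+2}-2\le\sqrt{8N}.\qedhere
\]
\end{proof}

\section{Subspace designs and quiver representations}\label{sec:5}

\subsection{Folded Wronskian}
Let $\gamma$ have order at least $m$, and let $W\subseteq\Fb[X]_{<m}$ have basis $f^1,\dots,f^s$. The folded Wronskian of \cite{GK16} is
\[
\Wr_W(x)=\det\bigl(f^l(\gamma^ux)\bigr)_{0\le u<s,\ 1\le l\le s}.
\]
For $\alpha\in\Fb^*$, the values $f(\gamma^u\alpha)$ with $0\le u<m$ are coordinates on $\Fb[X]_{<m}$. Let $S_\alpha(W)$ be the set $S^-(W)$ computed in these coordinates, and define the \emph{weight}
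\[
w_\alpha(W)=\Sigma S_\alpha(W)-\binom s2.
\]

\begin{lemma}\label{lem:wronskian}
The polynomial $\Wr_W$ is nonzero and has at most $s(m-s)$ nonzero roots. Its value at any fixed point is a linear form in the $p_S(W)$. It has at least $w_\alpha(W)$ roots among the points $\gamma^{i-s}\alpha$ with $1\le i<m$.
\end{lemma}
\begin{proof}
By Cauchy--Binet, $\Wr_W(x)=\sum_Sc_S\,p_S(W)\,x^{\Sigma S}$, where $c_S$ is the nonzero Vandermonde determinant of the elements $\gamma^i$, $i\in S$. The first two sentences follow as in Lemma~\ref{lem:few}.

Let $W^i$ be the space of $f\in W$ that vanish at $\gamma^u\alpha$ for all $0\le u<i$. Its dimension is the number of elements of $S_\alpha(W)$ that are at least $i$. At $x=\gamma^{i-s}\alpha$, the rows of the Wronskian matrix are the evaluations at $\gamma^u\alpha$ for $i-s\le u<i$. Those with $u\ge0$ vanish on $W^i$, and there are $\max(s-i,0)$ others. The corank is thus at least $\dim W^i-\max(s-i,0)$. Summing over $1\le i<m$ gives $\Sigma S_\alpha(W)-\binom s2$, and Lemma~\ref{lem:corank} applies.
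\end{proof}

The values $i<s$, where the rows overlap the vanishing conditions only in part, are what makes this count exact.

\begin{proof}[Proof of Theorem~\ref{thm:design}]
Take $\gamma\in\F$ of order at least $Mm$, and put $\alpha_j=\gamma^{(j-1)m}$. These points are $m$-separated. Let $H_j$ consist of the polynomials in $\F[X]_{<m}$ that vanish at $\gamma^u\alpha_j$ for $0\le u<t$.

Let $Z\subseteq\Gr(s,m)$ be the closed set of those $W'$ with $\dim(W'\cap H_j)\ge k_j$ for all $j$. It contains $W$. For $W'\in Z$, at least $k_j$ elements of $S_{\alpha_j}(W')$ are at least $t$, so
\[
w_{\alpha_j}(W')\ge\binom{s-k_j}2+k_jt+\binom{k_j}2-\binom s2=k_j(t-s+k_j).
\]
Put $c=\sum_jk_j(t-s+k_j)$. By Lemma~\ref{lem:wronskian}, $\Wr_{W'}$ has at least $c$ roots in a finite subset of $\Fb^*$ that does not depend on $W'$. As in the proof of Theorem~\ref{thm:rank}, some $W'\in Z$ has $\dim Z$ further nonzero roots. Hence
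\[
c+\dim Z\le s(m-s),
\]
which contains the stated inequality.

For a fixed $W'$, the subspaces $H'$ of codimension $t$ with $\dim(W'\cap H')\ge k_j$ form an irreducible Schubert variety. Its codimension is $k_j(t-s+k_j)$, since $k_j\ge s-t$. The group $\mathrm{GL}_m$ acts transitively on $\Gr(s,m)$, so the corresponding incidence variety in $\Gr(m-t,m)^M\times\Gr(s,m)$ is irreducible of codimension $c$. Lemma~\ref{lem:incidence} gives the last claim.
\end{proof}

\subsection{Construction for arbitrary quivers}
We now use one Wronskian at each vertex. Each arrow is chosen so that, modulo a prime, the condition it imposes splits into weights at its two ends.

Number the arrows $1,\dots,E$, where we may assume $E\ge1$, and let $N=\max_in_i$. Let $R$ be $\ZZ$ or $\F_p[T]$, according to the choice of $K$. Choose a prime element $\pi\in R$ whose residue field has more than $2EN$ elements and has polynomial size. Choose $\gamma\in R$ whose residue generates $(R/\pi)^*$. For the arrow $a$ put
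\[
\alpha_a=\gamma^{(2a-2)N},\qquad\beta_a=\gamma^{(2a-1)N}.
\]
The residues of these $2E$ elements are $N$-separated.

Let $V_i=K[X]_{<n_i}$. For $a:i\to j$, use the following coordinates on the source and the target:
\begin{equation}\label{eq:coords}
x_u=f(\gamma^u\alpha_a)\quad(0\le u<n_i),\qquad y_u=g(\gamma^{n_j-1-u}\beta_a)\quad(0\le u<n_j).
\end{equation}
Define $V_a$ by $y_u=\pi^ux_u$ for $u<\min(n_i,n_j)$, and $y_u=0$ for the remaining $u$. Its matrix can be computed in polynomial time by interpolation.

Extend the $\pi$-adic valuation to a valuation $\nu$ of $\overline K$ with $\nu(\pi)=1$, and let $\mO$ be its valuation ring. The residue field of $\mO$ is algebraically closed. Given a subspace $W\subseteq\overline K^n$, pick a Pl\"ucker coordinate of least valuation. The basis that is the identity matrix in the corresponding rows has entries in $\mO$, by Cramer's rule, and it generates $W\cap\mO^n$. Its residues span a subspace $\widetilde W$ of the same dimension as $W$, the \emph{reduction} of $W$.

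Reduction preserves orthogonality, so by comparing dimensions it commutes with taking orthogonal complements. It also commutes with the changes of coordinates \eqref{eq:coords}, whose determinants are units of $\mO$. Weights and Wronskians of reductions refer to the residues of $\gamma,\alpha_a,\beta_a$.

\begin{lemma}\label{lem:arrow}
Let $a:i\to j$. Suppose that $W_i$ and $W_j$ are subspaces over $\overline K$, of dimensions $e_i$ and $e_j$, with $V_aW_i\subseteq W_j$. Then
\[
w_{\alpha_a}(\widetilde W_i)+w_{\beta_a}(\widetilde W_j)\ge e_i(n_j-e_j).
\]
\end{lemma}
\begin{proof}
Let $A$ be $W_i$ in the coordinates $x_u$, and let $B$ be the orthogonal complement of $W_j$ in the coordinates $y_u$. Put $b=\dim B=n_j-e_j$. Pad the vectors of $A$ and $B$ with zeros to length $N$, and let $\Pi=\mathrm{diag}(\pi^u)$. The hypothesis says that $\Pi A$ is orthogonal to $B$. Put
\[
S=S^-(\widetilde A),\qquad S'=S^+(\widetilde{\Pi A}),\qquad T=S^-(\widetilde B).
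\]
By definition, $w_{\alpha_a}(\widetilde W_i)=\Sigma S-\binom{e_i}2$. The coordinates $y_u$ are listed in reverse order. So by Lemma~\ref{lem:pivot}(b), the set $T$ is the complement in $\{0,\dots,n_j-1\}$ of $\{n_j-1-u:u\in S_{\beta_a}(\widetilde W_j)\}$. Therefore
\[
\Sigma T=\binom{n_j}2-e_j(n_j-1)+\Sigma S_{\beta_a}(\widetilde W_j)=\binom b2+w_{\beta_a}(\widetilde W_j).
\]

Scale the Pl\"ucker coordinates $p_I$ of $A$ so that their least valuation is zero. Then $\nu(p_S)=0$ by Lemma~\ref{lem:pivot}(a). The Pl\"ucker coordinates of $\Pi A$ are $\pi^{\Sigma I}p_I$. By the same lemma, the one with $I=S'$ has least valuation among them. Hence
\[
\Sigma S'\le\Sigma S'+\nu(p_{S'})\le\Sigma S+\nu(p_S)=\Sigma S.
\]
Finally, $S'$ and $T$ are disjoint by Lemma~\ref{lem:pivot}(b). This gives
\[
\Sigma S+\Sigma T\ge\Sigma S'+\Sigma T\ge\binom{e_i+b}2=\binom{e_i}2+\binom b2+e_ib,
\]
and the lemma follows.
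\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quiver}]
Put $\mX=\prod_i\Gr(e_i,n_i)$ over $\overline K$, and put $c=\sum_{a:i\to j}e_i(n_j-e_j)$. Let $Z\subseteq\mX$ be the closed set of subrepresentations of $V$. Suppose that it is nonempty, of dimension $D$.

Choose $\xi_1,\dots,\xi_D\in\mO$ whose residues are distinct and lie outside $R/\pi$. Each condition $\prod_i\Wr_{W_i}(\xi_l)=0$ is linear in the projective coordinates of $\mX$. So some $(W_i)\in Z$ satisfies all of them. Computing the Wronskians in bases of the $W_i\cap\mO^{n_i}$ and reducing, we find that
\[
P(x)=\prod_i\Wr_{\widetilde W_i}(x)
\]
vanishes at the residues of all the $\xi_l$.

At each vertex, the points $\alpha_a$ of the outgoing arrows and $\beta_a$ of the incoming arrows have $N$-separated residues. Lemmas~\ref{lem:wronskian} and~\ref{lem:arrow} therefore show that $P$ also has at least $c$ roots in $(R/\pi)^*$. On the other hand, by Lemma~\ref{lem:wronskian}, $P$ is nonzero and has at most $\sum_ie_i(n_i-e_i)=\dim\mX$ nonzero roots. Hence $D\le\dim\mX-c$.

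Let $\mR$ be the space of all representations on the spaces $V_i\otimes\overline K$. The pairs consisting of a representation and a subrepresentation of dimension vector $(e_i)$ form a vector bundle over $\mX$, of codimension $c$ in $\mR\times\mX$. Its fiber over $V$ is $Z$. By Lemma~\ref{lem:incidence}, every representation has a subrepresentation of this dimension vector.
\end{proof}

\begin{thebibliography}{GRSZ26}

\bibitem[BCDZ25]{BCDZ25}
J.~Brakensiek, Y.~Chen, M.~Dhar, and Z.~Zhang.
From random to explicit via subspace designs with applications to local properties of codes.
Preprint, 2025.

\bibitem[BGH87]{BGH87}
J.~Buhler, R.~Gupta, and J.~Harris.
Isotropic subspaces for skewforms and maximal abelian subgroups of $p$-groups.
\emph{J. Algebra}, 108, 1987.

\bibitem[BY13]{BY13}
J.~Bourgain and A.~Yehudayoff.
Expansion in $\mathrm{SL}_2(\mathbb R)$ and monotone expanders.
\emph{Geom. Funct. Anal.}, 23, 2013.

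\bibitem[CB96]{CB96}
W.~Crawley-Boevey.
Subrepresentations of general representations of quivers.
\emph{Bull. London Math. Soc.}, 28, 1996.

\bibitem[CDG26]{CDG26}
G.~Cohen, D.~Doron, and N.~Goldgraber.
Algebraic-geometric Parvaresh--Vardy subspace designs and rank condensers.
arXiv:2609.32834, 2026.

\bibitem[DS11]{DS11}
Z.~Dvir and A.~Shpilka.
Towards dimension expanders over finite fields.
\emph{Combinatorica}, 31, 2011.

\bibitem[DSW07]{DSW07}
H.~Derksen, A.~Schofield, and J.~Weyman.
On the number of subrepresentations of a general quiver representation.
\emph{J. London Math. Soc.}, 76, 2007.

\bibitem[EH83]{EH83}
D.~Eisenbud and J.~Harris.
Divisors on general curves and cuspidal rational curves.
\emph{Invent. Math.}, 74, 1983.

\bibitem[FG15]{FG15}
M.~A. Forbes and V.~Guruswami.
Dimension expanders via rank condensers.
In \emph{Proc. RANDOM}, 2015.

\bibitem[GK16]{GK16}
V.~Guruswami and S.~Kopparty.
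Explicit subspace designs.
\emph{Combinatorica}, 36, 2016.

\bibitem[GRSZ26]{GRSZ26}
Z.~Guo, R.~Raj, C.~Shangguan, and Z.~Zhang.
Explicit rank extractors and subspace designs via function fields, with applications to strong blocking sets.
arXiv:2604.13431, 2026.

\bibitem[GRX21]{GRX21}
V.~Guruswami, N.~Resch, and C.~Xing.
Lossless dimension expanders via linearized polynomials and subspace designs.
\emph{Combinatorica}, 41, 2021.

\bibitem[GX13]{GX13}
V.~Guruswami and C.~Xing.
List decoding Reed--Solomon, algebraic-geometric, and Gabidulin subcodes up to the Singleton bound.
In \emph{Proc. STOC}, 2013.

\bibitem[GXY18]{GXY18}
V.~Guruswami, C.~Xing, and C.~Yuan.
Subspace designs based on algebraic function fields.
\emph{Trans. Amer. Math. Soc.}, 370, 2018. arXiv:1704.05992.

\bibitem[Har77]{Har77}
R.~Hartshorne.
\emph{Algebraic Geometry}.
Springer, 1977.

\bibitem[JR26]{JR26}
U.~Jezernik and M.~Reineke.
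Optimality of finite field dimension expanders.
arXiv:2610.32394, 2026.

\bibitem[KKM79]{KKM79}
T.~Kailath, S.-Y. Kung, and M.~Morf.
Displacement ranks of matrices and linear equations.
\emph{J. Math. Anal. Appl.}, 68, 1979.

\bibitem[LZ08]{LZ08}
A.~Lubotzky and E.~Zelmanov.
Dimension expanders.
\emph{J. Algebra}, 319, 2008.

\bibitem[MV03]{MV03}
E.~Mukhin and A.~Varchenko.
Solutions to the XXX type Bethe ansatz equations and flag varieties.
\emph{Cent. Eur. J. Math.}, 1, 2003.

\bibitem[Ols78]{Ols78}
A.~Yu. Ol'shanskii.
The number of generators and orders of abelian subgroups of finite $p$-groups.
\emph{Math. Notes}, 23, 1978.

\bibitem[Rei24a]{Rei24}
M.~Reineke.
Dimension expanders via quiver representations.
\emph{J. Comb. Algebra}, 8, 2024.

\bibitem[Rei24b]{Rei24b}
M.~Reineke.
Expander representations of quivers.
Preprint, 2024.

\bibitem[Sch92]{Sch92}
A.~Schofield.
General representations of quivers.
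\emph{Proc. London Math. Soc.}, 65, 1992.

\end{thebibliography}

\end{document}
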